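\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Def}{Definition}[section]
\newtheorem{Thm}[Def]{Theorem}
\newtheorem{Prop}[Def]{Proposition}
\newtheorem{Lemma}[Def]{Lemma}
\newtheorem{Rmk}[Def]{Remark}
\numberwithin{equation}{section}

\newcommand{\ra}{\rightarrow}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\HF}{\mathrm{HF}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\T}{\mathrm{T}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\htop}{h_{\mathrm{top}}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sa}{\mathsf{a}}
\newcommand{\ee}{\mathbf{e}}

\begin{document}
\title[Categorical entropy as minimal entropy]{Categorical entropy on Calabi--Yau hypersurfaces as minimal topological entropy on the mirror}
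\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Phi$ be a positive word in $\T_{\cO}$ and $-\otimes\cO(-1)$, involving both, on a Calabi--Yau hypersurface of dimension $d\geq3$. We prove that the categorical entropy $h_0(\Phi)$ is the infimum of the topological entropy over the mirror symplectic mapping class. More generally, for every $t$, the value $h_t(\Phi)$ is the infimum of a topological pressure whose potential is the Maslov index. Hence Fan's counterexamples to the conjecture of Kikuta and Takahashi do satisfy a theorem of Gromov--Yomdin type, namely the higher-dimensional form of Thurston's theorem on surfaces.
\end{abstract}

\maketitle

\section{Introduction}

Dimitrov--Haiden--Katzarkov--Kontsevich \cite{DHKK} attached to an endofunctor $\Phi$ of a triangulated category a function $h_t(\Phi)$ of a real variable $t$, its categorical entropy. The definition imitates topological entropy, and one would like to know when it \emph{is} a topological entropy.

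For a holomorphic automorphism of a compact K\"ahler manifold, Gromov and Yomdin \cite{Gro,Yom} showed that the topological entropy is the logarithm of the spectral radius on cohomology. Kikuta and Takahashi \cite{KT} conjectured the same formula for $h_0(\Phi)$, for every autoequivalence $\Phi$ of $\D^b(X)$. This holds on abelian varieties \cite{Fan2,Yos}. It fails on Calabi--Yau hypersurfaces of even dimension $d\geq4$, where Fan \cite{Fan} found that $\T_{\cO}\circ(-\otimes\cO(-1))$ has positive entropy and acts on cohomology with finite order.

Fan was guided by mirror symmetry and by Thurston's pseudo-Anosov maps which are invisible in homology \cite{Thu}. On a surface, however, there is a true theorem in place of the cohomological formula. The categorical entropy of a pseudo-Anosov class is the logarithm of its stretch factor \cite{DHKK}, and this is the \emph{least} topological entropy in the isotopy class \cite{FLP}. In this article, we prove the corresponding theorem for Fan's examples in all dimensions.

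Let $d\geq3$, $N=d+2$ and $\zeta=e^{2\pi i/N}$. Consider the Dwork pencil
$$
M_c=\{z_1\cdots z_N=c\,(z_1^N+\cdots+z_N^N)\}\subset\C\PP^{d+1}
$$
with the Fubini--Study form, and put $M=M_{c_0}$ for a small $c_0>0$. The group $\Gamma$ of diagonal matrices of $N$-th roots of unity with determinant one, taken modulo scalars, acts on $M$. The mirror of a hypersurface of degree $N$ is $M/\Gamma$, and we work upstairs on the closed manifold $M$. It has two distinguished symplectic mapping classes.
\begin{itemize}
\item The conifold monodromy $\tau$ around $c=1/N$. This is the product of the Dehn twists in the disjoint spheres $\gamma S$, $\gamma\in\Gamma$, where $S$ is the positive real locus of $M$.
\item The monodromy $\mu$ at the large complex structure limit. This is parallel transport along the short arc from $c_0$ to $\zeta^{-1}c_0$, followed by $z_1\mapsto\zeta z_1$.
\end{itemize}
They are the mirrors of $\T_{\cO}$ and $-\otimes\cO(-1)$, although we will not use homological mirror symmetry. Both carry natural gradings. For a graded symplectomorphism $f$, let $P_t(f)$ be the topological pressure obtained by counting orbits with the weight $e^{-t\cdot(\text{Maslov index})}$ (Definition \ref{Def:P}). In particular $P_0(f)=\htop(f)$. All symplectomorphisms are of class $C^\infty$.

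\begin{Thm}[= Theorem \ref{Thm:main}]\label{Thm:intro}
Let $X\subset\C\PP^{d+1}$ be a smooth hypersurface of degree $d+2$, with $d\geq3$. For integers $b_1,\ldots,b_s\geq0$, not all zero, put
\begin{align*}
\Phi&=\T_{\cO}^{b_s}\circ(-\otimes\cO(-1))\circ\cdots\circ\T_{\cO}^{b_1}\circ(-\otimes\cO(-1)),\\
\phi&=\tau^{b_s}\circ\mu\circ\cdots\circ\tau^{b_1}\circ\mu.
\end{align*}
Then for every $t\in\R$,
$$
h_t(\Phi)=\inf_{f}P_t(f),
$$
where $f$ runs over the graded symplectomorphisms of $M$ in the class $\phi$. In particular, $h_0(\Phi)=\inf_f\htop(f)$. One sequence of symplectomorphisms approaches the infimum for all $t$.
\end{Thm}

Thus the parameter $t$ acquires a dynamical meaning: it is the variable dual to the rotation number of Ruelle \cite{Rue}. The lower bound for $P_t$ comes from a general inequality.

\begin{Thm}[= Theorem \ref{Thm:Yomdin}]\label{Thm:introY}
Let $f$ be a graded symplectomorphism of a simply connected projective Calabi--Yau manifold of complex dimension at least three, and let $L_0,L_1$ be graded Lagrangian spheres. Then for every $t\in\R$,
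$$
\limsup_{n\ra\infty}\frac1n\log\sum_l\dim\HF^l(L_0,f^nL_1)e^{-lt}\leq P_t(f).
$$
\end{Thm}

Applied to Fan's autoequivalence, Theorem \ref{Thm:intro} computes the minimal entropy of a symplectic mapping class about which cohomology gives no information.

\begin{Prop}[= Proposition \ref{Prop:Fan}]
The infimum of the topological entropy in the symplectic mapping class $\tau\circ\mu$ is $-\log x$, where $x\in(0,1)$ solves $1-x^{d+2}=2(1-x)^{d+2}$. If $d$ is even, this class acts on $H^*(M;\C)$ with finite order.
\end{Prop}

We now describe the earlier work. At $t=0$, lower bounds like Theorem \ref{Thm:introY} are well established. See Frauenfelder--Schlenk \cite{FS}, \c{C}ineli--Ginzburg--G\"urel \cite{CGG}, Kim--Kwon \cite{KK} and Gong--Wang--Xue \cite{GWX}. The closest result is due to Bae and Lee \cite{BL}, who proved that categorical entropy is at most topological entropy on Weinstein manifolds. Our proof of Theorem \ref{Thm:introY} is a weighted form of these arguments. Symplectic mapping classes whose categorical entropy exceeds the homological bound appear in \cite{KO,BCJKL}. For \emph{smooth} isotopy classes, Wang and Wilkinson \cite{WW} constructed entropy minimizers, including for certain monodromies of hypersurfaces.

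The main point here is the opposite inequality, which requires symplectomorphisms that have almost no entropy beyond what Floer theory forces. We know of no earlier sharp result of this kind above the homological bound, apart from surfaces and examples derived from them.

The idea is as follows. We represent $\mu$ by an integrable map under which $S$ comes back to the spheres $\gamma S$ after $k$ steps in exactly $\chi(\cO(k))$ places. When the Dehn twists are very thin, an orbit is essentially a sequence of such returns, and Fan's equation becomes the renewal equation which counts these sequences. The difficulty is that orbits with long return times are not hyperbolic, and may create entropy at arbitrarily small scales. We control them by keeping all estimates polynomial in a cut-off time and using an effective form of Yomdin's theory.

\section{Preliminaries}

\subsection{Categorical entropy}
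Let $X$ be as in Theorem \ref{Thm:intro}. The objects $G=\oplus_{k=1}^{d+1}\cO(k)$ and $G'=\oplus_{j=1}^{d+1}\cO(-j)$ are split generators of $\D^b(X)$. We only need the following formula.

\begin{Prop}[\cite{DHKK,KT}]\label{Prop:DHKK}
Every autoequivalence $\Phi$ of $\D^b(X)$ satisfies
$$
h_t(\Phi)=\lim_{n\ra\infty}\frac1n\log\sum_l\dim\Hom^l(G,\Phi^nG')e^{-lt}.
$$
\end{Prop}

The spherical twist \cite{ST} fits into triangles $\Hom^\bullet(\cO,E)\otimes\cO\ra E\ra\T_{\cO}E$, and $\T_{\cO}\cO=\cO[1-d]$.

\subsection{Gradings and pressure}
In this section and the next, $M$ is any simply connected projective manifold of complex dimension $d\geq3$ with $c_1=0$, with a K\"ahler form in a multiple of an integral class. We follow the conventions of Seidel \cite{Sei1}.

A \emph{phase function} is a continuous map $\alpha$ from the bundle of Lagrangian planes of $M$ to $\R/\Z$ which is homotopic to $\det^2$ on each fibre. It is unique up to homotopy. A \emph{grading} of a plane $\Lambda$ is a real lift $\tilde\alpha(\Lambda)$ of its phase. A grading of a symplectomorphism is a lift of its action to graded planes. For a graded $f$, put
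$$
\ind(f,z):=\max_{\Lambda\subset T_zM}\big(\tilde\alpha(Df\Lambda)-\tilde\alpha(\Lambda)\big).
$$
The degree of a transverse pair of graded planes $(\Lambda_0,\Lambda_1)$ is a symplectic invariant, and it differs from $\tilde\alpha(\Lambda_1)-\tilde\alpha(\Lambda_0)$ by a bounded amount. Hence any one plane $\Lambda$ computes $\ind(f,z)$ up to an error which is bounded independently of $f$. It follows that
\begin{equation}\label{eq:add}
|\ind(f\circ g,z)-\ind(f,gz)-\ind(g,z)|\leq C.
\end{equation}

Let $B_n(z,\rho)$ be the set of $z'$ with $\dist(f^iz,f^iz')\leq\rho$ for $0\leq i<n$. A set is \emph{$(n,\rho)$-separated} if $z'\notin B_n(z,\rho)$ for any two distinct points $z,z'$ in it.

\begin{Def}\label{Def:P}
The \emph{Maslov pressure} of a graded symplectomorphism $f$ is
$$
P_t(f):=\lim_{\rho\ra0}\limsup_{n\ra\infty}\frac1n\log\sup_E\sum_{z\in E}e^{-t\ind(f^n,z)},
$$
where $E$ runs over the $(n,\rho)$-separated subsets of $M$.
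\end{Def}

This does not depend on the metric or on $\alpha$, and $P_0(f)=\htop(f)$.

\subsection{Dehn twists and Floer cohomology}
On $T^*S$ we use the form $d\xi\wedge dx$. A Lagrangian plane transverse to the fibres is a graph $\delta\xi=B\,\delta x$ with $B$ symmetric. A grading of the zero section extends by continuity to all these planes, and we call the result their \emph{canonical} grading. A transverse intersection point of the pair $(S,\mathrm{graph}\,dF)$ then has degree equal to its Morse index for $F$.

Let $S$ be a Lagrangian sphere, identified with the round unit sphere. Fix a smooth convex function $R:[0,\infty)\ra[0,\pi]$ which is affine near $0$, has $R(0)=\pi$, and vanishes exactly on $[1,\infty)$. Convexity gives
\begin{equation}\label{eq:R}
|R'|\geq R.
\end{equation}
The \emph{Dehn twist of width $\eps$} moves $(x,\xi)$ along the unit speed geodesic flow for time $R(|\xi|/\eps)$, and is the antipodal map on the zero section. It is graded so as to be trivial outside its support. Then $\tau_S(S)=S[1-d]$, which means that $\tau_S$ raises the grading of $S$ by $d-1$ \cite{Sei1}.

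A graded Lagrangian sphere has $H^1=H^2=0$, so it is unobstructed and its bounding cochain is unique up to equivalence. By \cite{FOOO}, a pair of such spheres has a $\Z$-graded Floer cohomology over the Novikov field. It is invariant under graded Hamiltonian isotopies of either sphere, and for transverse pairs it is computed by a complex generated by the intersection points. Note that every symplectic isotopy of $M$ is Hamiltonian.

\begin{Thm}[\cite{Sei2,Oh}]\label{Thm:LES}
For graded Lagrangian spheres $S,L_0,L_1$ in $M$, there is a long exact sequence
$$
\HF^\bullet(S,L_1)\otimes\HF^\bullet(L_0,S)\ra\HF^\bullet(L_0,L_1)\ra\HF^\bullet(L_0,\tau_SL_1)\xrightarrow{+1}.
$$
\end{Thm}

\subsection{Entropy at small scales}
We use two results from Yomdin's theory.

\begin{Thm}[\cite{Yom}]\label{Thm:local}
Let $f$ be a $C^\infty$ diffeomorphism of $M$, let $L$ be a compact submanifold, and let $\delta>0$. There are $\rho,C>0$ such that $\vol f^n(L\cap B_n(z,\rho))\leq Ce^{\delta n}$ for all $z$ and $n$.
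\end{Thm}

Call a map on a unit cube an \emph{$r$-chart} if its derivatives of orders $1,\ldots,r$ are bounded by $1$. The effective algebraic lemma of Binyamini--Novikov \cite[Theorem 1]{BN} says that a semialgebraic subset of a unit cube of fixed dimension is a union of images of $r$-charts, whose number is polynomial in $r$ and in the sum of the degrees of the defining polynomials. The following consequence is of the kind studied by Burguet--Liao--Yang \cite{BLY}. Derivatives are taken in a fixed finite atlas.

\begin{Lemma}\label{Lemma:tail}
There is a constant $C$ with the following property. Let $r\geq2$, $L\geq1$ and $\rho<1/C$. Suppose that $g:M\ra M$ satisfies $\|Dg\|\leq L$ and $\rho\|D^jg\|\leq1$ for $2\leq j\leq r$. Then for every $\rho'>0$, an $(n,\rho')$-separated subset of a ball $B_n(z,\rho)$ of $g$ has at most $C_{\rho'}(r^CL^{2d/r})^n$ points.
\end{Lemma}

\begin{proof}
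We recall Yomdin's argument. Take coordinates centred at the points $g^iz$ and magnified by $1/\rho$. In them, $g$ becomes a sequence of maps $g_i$ whose derivatives of orders $1,\ldots,r$ are at most $L$. The $\rho$-balls lie in a fixed cube $Q$.

Let $\sigma$ be an $r$-chart on $[0,1]^{2d}$ whose image meets $Q$. The chain rule gives $\|D^r(g_i\sigma)\|\leq(Cr)^rL$. Subdivide the domain into $(Cr)^{2d}L^{2d/r}$ cubes and rescale each of them. On each one, $g_i\sigma$ is now the sum of its Taylor polynomial $P$ of degree $r-1$ and a remainder of $C^r$ norm at most $1$. Apply the algebraic lemma to the part of the graph of $P$ where $P$ is within distance $1$ of $Q$, and subdivide again by a factor $Cr$. We obtain in total at most $r^CL^{2d/r}$ contracting maps $\sigma'$, whose images cover $(g_i\sigma)^{-1}(Q)$, such that each $g_i\sigma\sigma'$ is an $r$-chart.

By induction, $B_n(z,\rho)$ is covered by the images of $C(r^CL^{2d/r})^n$ maps $\sigma$ for which all $g^i\sigma$, $i<n$, have Lipschitz constant at most $C$. Each image contains boundedly many $(n,\rho')$-separated points.
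\end{proof}

\section{An inequality of Yomdin type}

\begin{Thm}\label{Thm:Yomdin}
Let $f$ be a graded symplectomorphism of $M$ and let $L_0,L_1$ be graded Lagrangian spheres. Then for every $t\in\R$,
$$
\limsup_{n\ra\infty}\frac1n\log\sum_l\dim\HF^l(L_0,f^nL_1)e^{-lt}\leq P_t(f).
$$
\end{Thm}

\begin{proof}
Choose finitely many Hamiltonian vector fields which span $TM$ along $L_0$. Their linear combinations give deformations $L_0^u$ of $L_0$, for $u$ in a small closed ball $U$, such that $U\times L_0\ra M$ is a submersion. Almost every $L_0^u$ is transverse to all the $f^nL_1$. The area formula gives the Crofton inequality
$$
\int_U\#(L_0^u\cap Z)\,du\leq C\vol Z
$$
for every measurable subset $Z$ of a $d$-dimensional submanifold; see \cite{CGG}.

An intersection point $f^nz\in L_0^u\cap f^nL_1$ has degree $\ind(f^n,z)+O(1)$. Hence for almost every $u$,
\begin{equation}\label{eq:count}
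\sum_l\dim\HF^l(L_0,f^nL_1)e^{-lt}\leq C\sum_{z\in L_1,\ f^nz\in L_0^u}e^{-t\ind(f^n,z)}.
\end{equation}

Let $\delta>0$. Cut orbits into pieces of a large fixed length $n_0$, and use (\ref{eq:add}) and the uniform continuity of $\ind(f^{n_0},\cdot)$. This shows that for small $\rho$, the function $\ind(f^n,\cdot)$ varies by at most $\delta n+C$ on every $B_n(z,\rho)$. We may assume that Theorem \ref{Thm:local} holds for this $\rho$ and for $L_1$. If $E$ is a maximal $(n,\rho)$-separated set, the balls $B_n(z,\rho)$ with $z\in E$ cover $M$. Integrating (\ref{eq:count}) over $U$, we bound its left side by
$$
Ce^{|t|\delta n}\sum_{z\in E}e^{-t\ind(f^n,z)}\vol f^n(L_1\cap B_n(z,\rho))
\leq C'e^{(1+|t|)\delta n}\sum_{z\in E}e^{-t\ind(f^n,z)}.
$$
Now let $n\ra\infty$, and then $\delta\ra0$.
\end{proof}

\section{An integrable model of the monodromy}

We return to the Dwork pencil. We will deform the equation so that it ignores the small coordinates, as Mikhalkin \cite{Mik} and Abouzaid \cite{Abo} do. The monodromy then becomes a translation along tori, as in the work of Zharkov \cite{Zha} and Hanlon \cite{Han}. We need an exact formula for all of its iterates near $S$.

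\subsection*{Notations}
\begin{itemize}
\item $p_j=|z_j|^2/|z|^2$ and $\theta_j=\arg z_j$, so that $\omega=\sum dp_j\wedge d\theta_j$.
\item $\Delta=\{p\in\R^N_{\geq0}:\sum p_j=1\}$.
\item For $k\geq1$, $a_k:=\chi(\cO_X(k))=\binom{k+N-1}{N-1}-\binom{k-1}{N-1}$. This is also the number of points $v\in\partial\Delta$ with $kv\in\Z^N$.
\item All auxiliary functions and charts are chosen in the Gevrey class defined by the bounds $\|D^jF\|\leq C^{j+1}(j!)^2$. This class contains bump functions, and is closed under composition, implicit functions and flows \cite{Kom}. The choice matters only at the end of Section \ref{Sec:pressure}.
\end{itemize}

Fix a small $\sigma>0$. Let $\kappa$ be a convex function with $\kappa(y)=0$ for $y\leq\sigma$ and $\kappa(y)=y-2\sigma$ for $y\geq3\sigma$, such that $\sqrt\kappa$ is Gevrey. Put
$$
W=\sum z_j^N,\qquad \widetilde W=|z|^N\sum\kappa(p_j)^{N/2}e^{iN\theta_j},
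$$
and
$$
Q_{c,u}=z_1\cdots z_N-c\big((1-u)W+u\widetilde W\big),\qquad 0\leq u\leq1.
$$
These functions are homogeneous of degree $N$ under $\C^*$. On the unit sphere, $\widetilde W\ra W$ in $C^1$ as $\sigma\ra0$. We choose $c_0$ very small in terms of $\sigma$. In particular, $\min_jp_j<\sigma/10$ on $\{Q_{c,u}=0\}$ when $|c|=c_0$.

On this zero set, for $|z|=1$, we have
$$
z_j\,\partial Q_{c,u}/\partial z_j=c\,(W-Nz_j^N+o(1)),\qquad|\bar\partial Q_{c,u}|=o(1)\,c_0,
$$
where $o(1)$ tends to zero with $\sigma$, uniformly in $c$ and $u$. Comparing the largest and the smallest $|z_j|$ shows that $|\partial Q_{c,u}|/c_0$ is bounded below. So the zero sets are smooth and their tangent spaces are nearly complex. Hence they are symplectic submanifolds of $\C\PP^{d+1}$.

A family of symplectic submanifolds has a parallel transport, whose velocity is $\omega$-orthogonal to the submanifolds. Transport in $u$ commutes with $\Gamma$, with $z_1\mapsto\zeta z_1$, and with complex conjugation. For $c=c_0$, a real zero with non-negative coordinates has positive coordinates, so transport also preserves the positive real locus. Therefore \emph{we may and will replace $M$ by $\{Q_{c_0,1}=0\}$}, and $S$ by its positive real locus.

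The map $p$ identifies $S$ with the boundary of
$$
\mathcal B=\Big\{p\in\Delta:\ (p_1\cdots p_N)^{1/N}\geq c_0^{2/N}\big(\textstyle\sum\kappa(p_j)^{N/2}\big)^{2/N}\Big\}.
$$
This is a convex body, since the left side is concave and the right side is convex. In the original pencil, transport along $[c_0,1/N)$ preserves the positive locus and shrinks it to the node $[1:\cdots:1]$. So the spheres $\gamma S$ are indeed the vanishing cycles.

Let $H:\R^N\ra\R$ be the convolution of $\min_jp_j$ with a smooth probability density which is symmetric in the variables and supported in $[-\sigma/20,\sigma/20]^N$. Then $H$ is symmetric and concave, and $\beta:=\nabla H$ takes values in $\Delta$. Where $p_j>\min p+\sigma/10$, the function $H$ does not depend on $p_j$. Thus on $M$, the map $\beta$ takes values in $\partial\Delta$, and $\beta_j\neq0$ implies $p_j<\sigma/5$.

The Hamiltonian flow $z_j\mapsto e^{-iu\beta_j(p)}z_j$ multiplies $z_1\cdots z_N$ by $e^{-iu}$. Near $M$ it rotates only coordinates which $\widetilde W$ ignores. So it carries $M$ to $\{Q_{c,1}=0\}$ with $c=e^{-iu}c_0$, and the monodromy is represented by
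\begin{equation}\label{eq:mu}
\mu(z)=A(z)z,\qquad A(z)=\mathrm{diag}(\zeta,1,\ldots,1)\cdot\mathrm{diag}\big(e^{-2\pi i\beta_j(p)/N}\big).
\end{equation}
This map commutes with $\Gamma$. Since $\mu^k(z)=A(z)^kz$, we have $\|D\mu^{\pm k}\|\leq Ck$ for $k\geq1$.

We next fix the gradings. Write $Q=Q_{c_0,1}$, and let $\mathbf n$ be the vector orthogonal to $\ker\partial Q$ with $\partial Q(\mathbf n)=1$. The formula $\Omega(e_1,\ldots,e_d)=\det_\C(z,\mathbf n,e_1,\ldots,e_d)$ defines a complex $d$-form on $M$. It does not vanish on Lagrangian planes, because $TM$ is nearly complex, and it deforms to the holomorphic volume form as $u\ra0$. We use the phase function $\frac1{2\pi}\arg\Omega^2$. The form $\Omega$ is real on $S$. It is preserved by every constant diagonal unitary matrix of determinant one which locally preserves $Q$. So $\Gamma$ preserves $\Omega$, and we give every $\gamma S$ the grading $0$.

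By (\ref{eq:mu}), we can write $D_z\mu^k=A(z)^k(\id+kE_z)$. Here $u\mapsto\id+uE_z$ is the derivative at $z$ of the local flow which rotates $\theta$ by $-\frac{2\pi}Nu(\beta-\beta(z))$. The constant matrix $A(z)$ preserves $\Omega$ near $z$. We grade $\mu$ by following the phase along the path $\id+uE_z$, $0\leq u\leq1$. Then $\mu^k$ is graded by the same path with $0\leq u\leq k$. Along this path, the value of $\Omega$ on a Lagrangian frame is a polynomial in $u$ of degree at most $d$ without real zeros. Hence
\begin{equation}\label{eq:indmu}
|\ind(\mu^k,z)|\leq d\qquad\text{for all }k\geq0\text{ and }z\in M.
\end{equation}

For $v\in\partial\Delta$, define a function on $S$ and a compact subset of $S$ by
$$
F_v:=\frac{2\pi}N\big(H(p)-\langle v,p\rangle\big),\qquad C_v:=\{x\in S:\beta(x)=v\}.
$$

\begin{Lemma}\label{Lemma:return}
There are a Weinstein neighbourhood of $S$, with coordinates $(x,\xi)\in T^*S$, and constants $\rho_0,C>0$ with the following properties. Write $U_\rho=\{|\xi|\leq\rho\}$, and let $k\geq1$.
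\begin{enumerate}
\item If $0\leq\rho\leq\rho_0$, $(x,\xi)\in U_\rho$ and $\mu^k(x,\xi)\in\Gamma U_\rho$, then $\dist(k\beta(x),\Z^N)\leq C\rho$.
\item If $m\in\Z^N$, $|k\beta(x)-m|<\rho_0$ and $|\xi|<\rho_0$, then $m/k\in\partial\Delta$ and
$$
\mu^k(x,\xi)=\gamma_m\cdot\big(x,\ \xi+k\,dF_{m/k}(x)\big),
$$
where $\gamma_m\in\Gamma$ depends only on $m$. At these points $\mu^k$ preserves canonical gradings.
\end{enumerate}
\end{Lemma}

\begin{proof}
Near $S$, the equation of $M$ is
$$
\mathcal E(p,\theta):=c_0\sum_j\kappa(p_j)^{N/2}e^{i(N\theta_j-\sum\theta_l)}-\sqrt{p_1\cdots p_N}=0.
$$
For $0\leq u\leq1$, consider the germ along $S$ of
$$
M^u=\{\mathrm{Re}\,\mathcal E(p,u\theta)=0,\ \ u^{-1}\mathrm{Im}\,\mathcal E(p,u\theta)=0\},
$$
where $M^0$ is defined as the limit. These germs have the same tangent spaces along $S$, so they are all symplectic. The germ $M^0$ is a vector bundle over $S$, and $\xi=-\sum\theta_j\,dp_j|_{TS}$ identifies it symplectically with $T^*S$. Parallel transport from $M^0$ to $M^1=M$ fixes $S$, and gives our Weinstein neighbourhood.

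Where $p_i,p_j<\sigma$, the Hamiltonian vector field of $p_i-p_j$ is tangent to every $M^u$. So the transport preserves $p_i-p_j$ there. Call $i$ \emph{small} at $x\in S$ if $p_i(x)<\sigma/2$. After shrinking the neighbourhood, $p_i-p_j$ is constant along the cotangent fibre at $x$ whenever $i$ and $j$ are small at $x$. This has two consequences. First, $\beta(x,\xi)=\beta(x)$. Second, let $y\in\R^N$ be a short vector with $\sum y_j=0$ which is supported on the small indices. Then the rotation $\theta\mapsto\theta-y$ is the translation $\xi\mapsto\xi+\langle y,dp\rangle$, since both are the time-one map of the same Hamiltonian.

On $\Gamma U_\rho$, all the differences $\theta_i-\theta_j$ are within $C\rho$ of $\frac{2\pi}N\Z$. So in (1), all $k(\beta_i-\beta_j)$ are within $C\rho$ of $\Z$. Some $\beta_j(x)$ is zero, and (1) follows.

In (2), if $\rho_0$ is small then $m\geq0$, $\sum m_j=k$, and $m_j=0$ whenever $\beta_j(x)=0$. By (\ref{eq:mu}), $\mu^k$ is the rotation $\theta\mapsto\theta-\frac{2\pi}N(k\beta-m)$ followed by $\gamma_m=\mathrm{diag}(\zeta^{k-m_1},\zeta^{-m_2},\ldots,\zeta^{-m_N})$. This gives the formula. The rotations by $-\frac{2\pi}Nu(k\beta-m)$, $0\leq u\leq1$, are fibre translations, so they preserve canonical gradings. Their derivatives agree with $\id+ukE_z$ up to matrices which preserve $\Omega$, so they induce the chosen grading of $\mu^k$.
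\end{proof}

For a non-empty proper subset $I\subset\{1,\ldots,N\}$, let $S_I'$ be the compact set of points of $S$ where $p_i\leq p_j$ for all $i\in I$ and $j\notin I$. As $H$ is symmetric and concave, $\beta_i>\beta_j$ implies $p_i<p_j$. In particular, $C_v\subset S_I'$ when $I$ is the support of $v$.

\begin{Lemma}\label{Lemma:concave}
For each $I$ there is a chart, which identifies an open set $S_I\supset S_I'$ with a convex subset of $\R^d$, with the following property. For every $v\in\partial\Delta$ with support $I$, the function $F_v$ is concave in this chart, its critical set in $S_I$ is $C_v$, and $C_v\neq\emptyset$.
\end{Lemma}

\begin{proof}
Let $w=\frac{|I|}N(1,\ldots,1)-\sum_{i\in I}e_i$. The sphere $S$ is a level set of $\Theta=\frac12\sum\log p_j-\log\sum\kappa(p_j)^{N/2}$, and
$$
d\Theta(w)=-\frac1{2N}\sum_{i\in I,\,j\notin I}\Big(\frac1{p_i}-\frac1{p_j}\Big)+O(1).
$$
This is negative on $S_I'$, because $c_0$ is small. Let $S_I=\{x\in S:d\Theta(w)<0\}$. Since $\mathcal B$ is convex, projection along $w$ exhibits $S_I$ as the graph of a concave function on an open convex set. This projection is our chart. On $\R^N$, the function $F_v$ is concave and has $dF_v(w)=\frac{2\pi}N(1-\sum_{i\in I}\beta_i)\geq0$. Hence its restriction to the graph is concave.

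To find a point of $C_v$, first suppose that the $p_j$ with $j\notin I$ are so large that $H$ ignores them. Then $F_v$ is a function of $(p_i)_{i\in I}$ modulo a common translation. It tends to $-\infty$ at infinity, because $v_i>0$ for $i\in I$. So it has a maximum, where $\beta=v$, and there the $p_i$ differ by at most $\sigma/10$. Set $p_j=\min_{i\in I}p_i+\sigma/5$ for $j\notin I$, and translate so that $\sum p_j=1$. This point is near the barycentre, so it is interior to $\mathcal B$. Moving in the direction $w$ does not change $\beta$, and we reach $S$ at a point of $C_v$.

Finally, the critical points of a concave function are its maxima. The maximum of $F_v$ on $\R^N$ is attained exactly where $\beta=v$. So the critical set in $S_I$ is $C_v$.
\end{proof}

\begin{Lemma}\label{Lemma:HF}
For $k\geq1$, the space $\bigoplus_{\gamma\in\Gamma}\HF^\bullet(\gamma S,\mu^kS)$ is concentrated in degree $d$ and has dimension $a_k$.
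\end{Lemma}

\begin{proof}
By Lemma \ref{Lemma:return}, the points of $S$ which $\mu^k$ sends to $\Gamma S$ form the $a_k$ disjoint sets $C_v$ with $kv\in\Z^N$. A neighbourhood of $C_v$ is sent to a translate of the graph of $k\,dF_v$, with its canonical grading. Centre the chart of Lemma \ref{Lemma:concave} at a point of $C_v$. Replace $S$ by the graph of $\eta\,dF$, where $F=-|x|^2/2$ near each $C_v$ and $\eta>0$ is small. Each $C_v$ then contributes exactly one intersection point, which is a non-degenerate maximum of $kF_v+\eta F$. All the generators have degree $d$, so the differential vanishes.
\end{proof}

\section{Computation of categorical entropy}

In this section we run the argument of \cite[Lemma 3.2]{Fan} on both sides of the mirror. Fix $t\in\R$. Extend $b_i$ periodically to all $i\in\Z$, and put
$$
q=e^{-(d-1)t},\qquad w_i=q+q^2+\cdots+q^{b_i}.
$$
For $\lambda>0$, define a matrix indexed by the classes $i\in\Z/s$ with $b_i>0$:
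$$
\mathcal A(\lambda)_{ij}:=w_j\sum_{k\geq1,\ k\equiv j-i}a_ke^{-k\lambda}.
$$
Its entries decrease continuously and strictly from $\infty$ to $0$. So there is a unique $\lambda_t>0$ for which $\mathcal A(\lambda_t)$ has spectral radius one. For $s=b_1=1$, this condition is Fan's equation $\sum_{k\geq1}a_ke^{-k\lambda}=e^{(d-1)t}$.

\begin{Prop}\label{Prop:lower}
We have $h_t(\Phi)=s\lambda_t$. Moreover, $P_t(f)\geq s\lambda_t$ for every graded symplectomorphism $f$ in the class $\phi$.
\end{Prop}

\begin{proof}
For a graded Lagrangian sphere $L$ and $k\geq0$, put
$$
V_k(L)=\bigoplus_{\gamma}\HF^\bullet(\gamma S,\mu^kL),\qquad Z_k(L)=\sum_l\dim V_k^l(L)\,e^{-(l-d)t}.
$$
Call $L$ \emph{pure} if every $V_k(L)$, $k\geq0$, lives in degrees congruent to $1$ modulo $d-1$. We claim that if $L$ is pure, then so is $\tau L$, and
\begin{equation}\label{eq:step}
Z_0(\tau L)=qZ_0(L),\qquad Z_k(\tau L)=Z_k(L)+qa_kZ_0(L)\quad(k\geq1).
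\end{equation}

Apply the twists in the spheres $S'=\gamma'S$ one at a time. For $k=0$, the twist $\tau_{S'}$ raises the degrees in $\HF^\bullet(S',L)$ by $d-1$, and does not change the other summands. For $k\geq1$, use Theorem \ref{Thm:LES} with $L_0=\mu^{-k}\gamma S$. By Lemma \ref{Lemma:HF}, the first term lives in degrees congruent to $2$, while the second lives in degrees congruent to $1$. Since $d-1\geq2$, the map between them is zero. So the twist adds to $V_k(L)$ exactly $a_k$ copies of $\HF^\bullet(S',L)$, with degrees raised by $d-1$. This proves the claim.

Let $S_0=S$ and $S_n=\tau^{b_n}\mu S_{n-1}$. The sphere $\mu S$ is pure by Lemma \ref{Lemma:HF}, and $\mu$ preserves purity. So (\ref{eq:step}) gives, for $k\geq1$,
$$
Z_k(S_0)=a_k,\qquad Z_k(S_n)=Z_{k+1}(S_{n-1})+w_na_kZ_1(S_{n-1}).
$$
The solution is
\begin{equation}\label{eq:Z}
Z_k(S_n)=a_{n+k}+\sum_{r\geq1}\ \sum_{0<i_1<\cdots<i_r\leq n}a_{i_1}w_{i_1}a_{i_2-i_1}w_{i_2}\cdots w_{i_r}a_{n+k-i_r}.
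\end{equation}
Let $\lambda>0$. Up to a convergent series, $\sum_nZ_1(S_n)e^{-n\lambda}$ is obtained by pairing $\sum_r\mathcal A(\lambda)^{r-1}$ with two positive vectors. Hence it converges exactly when $\lambda>\lambda_t$. The numbers $a_k$ increase, so $Z_1(S_n)$ increases with $n$, and we get
$$
\limsup_{n\ra\infty}\frac1n\log Z_1(S_{ns})=s\lambda_t.
$$
Since $f^nS$ is Hamiltonian isotopic to $S_{ns}$, Theorem \ref{Thm:Yomdin} gives $P_t(f)\geq s\lambda_t$.

On $X$, put $V_k(E)=\Hom^\bullet(\cO,E(-k))$ and start from $E=\cO(-j)$. The triangle of $\T_{\cO}$ gives (\ref{eq:step}) in the same way, because $\Hom^\bullet(\cO,\cO(-k))=\C^{a_k}[-d]$. We obtain (\ref{eq:Z}) with the index of the first factor of each term raised by $j$. For $j\leq d+1$ we have $a_k\leq a_{k+j}\leq Ca_k$. So the sum in Proposition \ref{Prop:DHKK} is within a bounded factor of $Z_1(S_{ns})$, and $h_t(\Phi)=s\lambda_t$.
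\end{proof}

\section{Computation of minimal pressure}\label{Sec:pressure}

We can now state the main theorem in its precise form.

\begin{Thm}\label{Thm:main}
Every graded symplectomorphism $f$ in the class $\phi$ satisfies $P_t(f)\geq h_t(\Phi)$. There are graded symplectomorphisms $f_K$ in this class such that
$$
\lim_{K\ra\infty}P_t(f_K)=h_t(\Phi)\qquad\text{for every }t\in\R.
$$
\end{Thm}

By Proposition \ref{Prop:lower}, it remains to construct $f_K$ with $\limsup_KP_t(f_K)\leq s\lambda_t$.

\subsection*{Notations}
\begin{itemize}
\item $K$ is a large integer. Constants $C$, and those implied by $O(\cdot)$, do not depend on $K$.
\item $\eta=K^{-A}$, $\eps=\eta^6$ and $\rho=e^{-\sqrt K}$. Here $A$ is a large constant. In bounds of the form $K^C\eta^j$, the exponent $C$ does not depend on $A$, and we take $A$ large compared with all such exponents.
\item A \emph{label} of length $k$ is a pair $\sa=(k,v)$ with $1\leq k\leq K$, $v\in\partial\Delta$ and $kv\in\Z^N$. There are $a_k$ labels of length $k$.
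\item For each $v$ which occurs in a label, $k_v$ is the least positive integer with $k_vv\in\Z^N$. Near $C_v$ we use the chart of Lemma \ref{Lemma:concave}, with the origin at a point of $C_v$. We write $\ee$ for the first basis vector of this chart.
\end{itemize}

We first perturb $\mu$. The purpose is to make the returns of length at most $K$ non-degenerate, and to make each of them end at a point where none of them begins.

The regions $\{|\beta(x)-v|<K^{-3},\ |\xi|<K^{-3}\}$ are disjoint, since distinct points $v$ are at least $K^{-2}$ apart. Each lies over the corresponding $S_I'$, since the non-zero coordinates of $v$ are at least $1/K$. On each region take a cut-off function which equals $1$ where both quantities are below $K^{-3}/2$, and whose $j$-th derivatives are at most $K^{Cj}(j!)^2$. Use it to cut off the Hamiltonians which generate $\xi\mapsto\xi-\eta x$ and $x\mapsto x+\eta^2\ee$. Compose the two time-one maps, and extend $\Gamma$-equivariantly. We obtain a Hamiltonian diffeomorphism $\nu$, joined to the identity by an isotopy of $C^1$ size $K^C\eta$, with
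$$
\nu(x,\xi)=(x+\eta^2\ee,\ \xi-\eta x)\qquad\text{where }|\beta(x)-v|,\,|\xi|<K^{-3}/4.
$$
Put $\psi:=\nu\circ\mu$.

\begin{Lemma}\label{Lemma:psi}
For $k\leq K$, the map $\psi^k$ is within $\sqrt\eta$ of $\mu^k$ in $C^1$. For all $k\geq0$,
$$
\|D\psi^{\pm k}\|\leq(CK)^{1+k/K},\qquad|\ind(\psi^k,z)|\leq C(1+k/K).
$$
\end{Lemma}

\begin{proof}
The maps $\mu^j$ with $j\leq K$ are $CK$-Lipschitz. A telescoping sum therefore gives $\dist(\psi^jz,\mu^jz)\leq K^C\eta$ for $j\leq K$. So $D\psi(\psi^jz)=D\mu(\mu^jz)+O(K^C\eta)$ in charts. Any product of consecutive matrices $D\mu(\mu^jz)$ has norm at most $CK$. Expanding the product, we get $\|D\psi^k-D\mu^k\|\leq K^C\eta$ for $k\leq K$.

The same estimate holds along the isotopy from $\nu$ to the identity. The inverse of a symplectic matrix has norm comparable to that of the matrix. Hence $\|D\psi^{\pm k}\|\leq CK$ for $k\leq K$, and the image of any plane moves by a small angle during the isotopy. By (\ref{eq:indmu}), $\ind(\psi^k,z)$ is bounded for $k\leq K$. The general case follows by iteration and (\ref{eq:add}).
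\end{proof}

For a label $\sa=(k,v)$, put $\ell=k/k_v$ and
$$
G_v(x)=k_vF_v(x)-\frac\eta2|x|^2,\qquad G_\sa(x)=\sum_{i=0}^{\ell-1}G_v(x+i\eta^2\ee).
$$
By Lemma \ref{Lemma:concave}, both functions have Hessian at most $-\eta$. Also $dG_v(0)=0$, so $|dG_\sa(0)|\leq K^C\eta^2$. Hence $G_\sa$ has a unique critical point $x_\sa$, and $|x_\sa|\leq K^C\eta$. Put $y_\sa=x_\sa+\ell\eta^2\ee$.

\begin{Lemma}\label{Lemma:short}
\begin{enumerate}
\item Suppose that $1\leq k\leq K$, $z=(x,\xi)\in U_{C\eps}$ and $\psi^kz\in\Gamma U_{C\eps}$. Then there is a label $\sa$ of length $k$ such that, near $z$,
$$
\psi^k(x,\xi)=\gamma_\sa\cdot\big(x+\ell\eta^2\ee,\ \xi+dG_\sa(x)\big)
$$
with $\gamma_\sa\in\Gamma$. Here $\psi^k$ preserves canonical gradings, and $|x-x_\sa|=O(\eta^5)$.
\item For any two labels, $\dist(y_\sa,x_{\sa'})\geq\eta^3/(CK)$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(1) By Lemma \ref{Lemma:psi} and Lemma \ref{Lemma:return}, there is a label $(k,v)$ with $|k\beta(x)-kv|\leq C\sqrt\eta$. Let $1\leq j\leq k$. The point $\mu\psi^{j-1}z$ is within $C\sqrt\eta$ of $\mu^jz$.

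If $k_v$ does not divide $j$, then $j\beta(x)$ is at distance at least $1/(2K)$ from $\Z^N$. So $\mu^jz\notin\Gamma U_{1/(CK)}$, and $\mu\psi^{j-1}z$ lies outside the support of $\nu$. If $k_v$ divides $j$, Lemma \ref{Lemma:return}(2) puts $\mu\psi^{j-1}z$ in a translate of the region where the formula for $\nu$ holds. Modulo $\Gamma$, the map $\psi^k$ is therefore the $\ell$-th iterate of
$$
(x,\xi)\mapsto\big(x+\eta^2\ee,\ \xi+dG_v(x)\big).
$$
This gives the formula. The isotopy to $\nu$ preserves cotangent fibres in that region, so canonical gradings are preserved. Finally $dG_\sa(x)=O(\eps)$, and concavity gives $|x-x_\sa|=O(\eps/\eta)$.

(2) If the labels have different points $v$, then $\beta(y_\sa)$ and $\beta(x_{\sa'})$ differ by at least $K^{-2}/2$, and we are done. Suppose that they have the same $v$. The numbers $\partial_\ee G_v(x_\sa+i\eta^2\ee)$ drop by at least $\eta^3$ when $i$ increases by one, and their sum over $0\leq i<\ell$ is zero. Hence $\partial_\ee G_v(x_\sa)\geq0$ and $\partial_\ee G_v(y_\sa)\leq-\eta^3$. The same holds for $\sa'$. So the values of $\partial_\ee G_v$ at $y_\sa$ and $x_{\sa'}$ differ by at least $\eta^3$, while its derivative is $O(K)$.
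\end{proof}

We also need to avoid antipodal pairs. Identify $S$ with the round sphere by a Gevrey diffeomorphism, in the isotopy class which $S$ has as a vanishing cycle. Compose it with the time-one map $g_u$ of the vector field $x\mapsto u-\langle u,x\rangle x$, where $u$ lies in a small fixed ball in $\R^{d+1}$. For any $x$ and $y$, take a unit vector orthogonal to both. The component of $g_u(x)+g_u(y)$ along this vector has derivative at least $1$ when $u$ moves in the same direction. So the set of $u$ for which $g_u(x)$ and $g_u(y)$ are within $\eta^4$ of being antipodal has measure $O(\eta^4)$. The union of these sets over all pairs $(y_\sa,x_{\sa'})$ has measure at most $K^C\eta^4$. We choose $u$ outside it. In the resulting round metric,
\begin{equation}\label{eq:gap}
\eta^4\leq\dist(y_\sa,x_{\sa'})\leq\pi-\eta^4\qquad\text{for all labels }\sa,\sa'.
\end{equation}
These metrics lie in a fixed compact family, so all constants remain uniform in $K$.

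Let $\tau_\eps$ be the $\Gamma$-equivariant product of the Dehn twists of width $\eps$ for this metric, and let $\mathcal T\subset\Gamma U_{C\eps}$ be its support. Define
$$
f_K:=\tau_\eps^{b_s}\circ\psi\circ\cdots\circ\tau_\eps^{b_1}\circ\psi.
$$
A fibre dilation conjugates $\tau_\eps$ to a twist of fixed width, and it preserves the graded vertical planes. Hence $\ind(\tau_\eps,z)=O(1)$ and $\|D\tau_\eps^{\pm1}\|=O(1/\eps)$.

\begin{Lemma}\label{Lemma:twist}
Let $1\leq b\leq\max b_i$. Suppose that $\tau_\eps^b(y,\xi^-)=(x,\xi^+)$, where $y$ and $x$ are within $C\eta^5$ of $y_\sa$ and $x_{\sa'}$ respectively. Then the angle $\vartheta=bR(|\xi^-|/\eps)$ lies in $((j-1)\pi,j\pi)$ for some $j\in\{1,\ldots,b\}$, which we call the \emph{branch}. Moreover:
\begin{enumerate}
\item For fixed $j$, the covectors $\xi^\pm$ are smooth functions of $(y,x)$, with first derivatives $O(\eta^2)$.
\item A canonically graded plane $\delta\xi^-=B\,\delta y$ with $B\leq-\eta/2$ is sent to a plane $\delta\xi^+=B'\delta x$ with $\|B'\|\leq\eta/2$. The grading of the image exceeds the canonical one by $j(d-1)$.
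\end{enumerate}
\end{Lemma}

\begin{proof}
We have $\vartheta\equiv\pm\dist(y,x)$ modulo $2\pi$. By (\ref{eq:gap}), $\vartheta$ is at distance at least $\eta^4/2$ from $\pi\Z$. For each $j$ there is exactly one geodesic from $y$ to $x$ with length in $((j-1)\pi,j\pi)$. Its length has bounded derivatives in $(y,x)$, and its directions at the two ends have derivatives $O(\eta^{-4})$. Also $|\xi^\pm|=\eps R^{-1}(\vartheta/b)$, and the derivative of $R^{-1}$ is $O(\eta^{-4})$ by (\ref{eq:R}). Since $\eps=\eta^6$, this proves (1).

On the plane in (2), we have
$$
\tfrac\eta2|\delta y|\leq|\delta\xi^-|\leq C\eta^2(|\delta y|+|\delta x|).
$$
Hence $|\delta y|\leq C\eta|\delta x|$ and $|\delta\xi^+|\leq C\eta^2|\delta x|$, which bounds $B'$. The same argument applies to $uB$ for all $1\leq u\leq\infty$. So the change of grading is the same as for the vertical plane, graded as a limit of negative definite graphs.

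Away from the zero section, $\tau_\eps^b$ is the time-one map of a function of $|\xi|$, and it is graded by this flow. The image of the vertical plane is transverse to the fibres as long as $\vartheta\in((j-1)\pi,j\pi)$ and $d\vartheta/d|\xi|<0$. These conditions define a connected set of germs, so the change of grading depends only on $j$. We may thus compute it for $\tau_\eps^j$ near the zero section, and by continuity on the zero section. There the derivative is a power of the antipodal map composed with $(\delta x,\delta\xi)\mapsto(\delta x-c\,\delta\xi,\delta\xi)$, for some $c>0$. The images of the planes $\delta\xi=-u\,\delta x$, $0\leq u\leq\infty$, are all transverse to the fibres. So the change is the same as for the plane $TS$, and this is $j(d-1)$.
\end{proof}

We now code the orbits. Let $n$ be a multiple of $s$. For $z_0\in M$ and $1\leq i\leq n$, put $z_i=\tau_\eps^{b_i}\psi(z_{i-1})$. A time $i\geq1$ is a \emph{visit} if $b_i>0$ and $z_i\in\mathcal T$. At all other times, $z_i=\psi(z_{i-1})$. The interval between two consecutive visits is a \emph{gap}. A gap is \emph{short} if its length is at most $K$, and \emph{long} otherwise. A visit is \emph{regular} if it lies between two short gaps. The other visits, and the time $0$, are \emph{marked}.

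For each $k\geq0$, fix a partition of $M$ into at most $C\rho^{-4d}(CK)^{2dk/K}$ cells of diameter at most $\rho^2(CK)^{-k/K}$, where $CK$ is as in Lemma \ref{Lemma:psi}. The \emph{itinerary} of $z_0$ consists of:
\begin{itemize}
\item the set of visits;
\item the label of each short gap, given by Lemma \ref{Lemma:short};
\item the branch $j_i$ of each regular visit $i$, given by Lemma \ref{Lemma:twist};
\item for each marked time $i$, the cell of the $k$-th partition which contains $z_i$, where $k$ is the time until the next visit, or until $n$ if there is none.
\end{itemize}

\begin{Lemma}\label{Lemma:code}
\begin{enumerate}
\item If $z_0$ and $z_0'$ have the same itinerary, then $\dist(z_i,z_i')\leq\rho$ for $0\leq i\leq n$.
\item Let $n'$ be the total time spent outside short gaps. Then
$$
\ind(f_K^{n/s},z_0)=(d-1)\sum_{i\ \mathrm{regular}}j_i+O(1+n'/K).
$$
\end{enumerate}
\end{Lemma}

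\begin{proof}
(1) From a marked time until just before the next visit, the two orbits are within $CK\rho^2$ of each other by Lemma \ref{Lemma:psi}. It remains to treat a maximal run of $r\geq2$ short gaps, with labels $\sa_1,\ldots,\sa_r$. The visits at both ends of the run are marked. The two orbits start near the same sphere and have the same labels, so they visit the same spheres throughout.

Let $x_i$ and $x_i'$ be the base points at the start of the $i$-th gap of the run, and put $D_i=|x_i-x_i'|$. Then $D_1\leq C\rho^2$. Going back by one gap from the last visit, we also get $D_r\leq K^C\rho^2$. Write $y_i$ for the base point at the end of the $i$-th gap. It differs from $x_i$ by a constant which depends only on $\sa_i$. For $1<i<r$, Lemmas \ref{Lemma:short} and \ref{Lemma:twist} give
$$
dG_{\sa_i}(x_i)=\xi^-(y_i,x_{i+1})-\xi^+(y_{i-1},x_i).
$$
The other orbit satisfies the same equation, because the branches agree. Subtracting, and using the concavity of $G_{\sa_i}$, we get
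$$
\eta D_i\leq C\eta^2(D_{i-1}+D_i+D_{i+1}).
$$
Hence $D_i\leq\frac12\max(D_{i-1},D_{i+1})$, and so every $D_i$ is at most $\max(D_1,D_r)$. Lemma \ref{Lemma:twist}(1) now controls the covectors, and Lemma \ref{Lemma:psi} controls the times inside the gaps. All the distances are at most $K^C\rho^2$, which is less than $\rho$.

(2) At the start of a maximal run of short gaps, take the plane $\delta\xi=0$ with its canonical grading. Over a short gap, the matrix $B$ changes by the Hessian of $G_\sa$. So $\|B\|\leq\eta/2$ becomes $B\leq-\eta/2$. At the next regular visit, Lemma \ref{Lemma:twist}(2) restores $\|B\|\leq\eta/2$ and adds $j_i(d-1)$ to the grading. Canonical gradings are bounded, so the run contributes $(d-1)\sum j_i+O(1)$. There are $O(1+n'/K)$ runs and marked visits, and the twists at marked visits contribute $O(1)$ each. The remaining times contribute $O(1+n'/K)$ by Lemma \ref{Lemma:psi}. We conclude by (\ref{eq:add}).
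\end{proof}

The estimate for $D_i$ is the usual mechanism of an anti-integrable limit in the sense of Aubry--Abramovici \cite{AA}.

\begin{proof}[Proof of Theorem \ref{Thm:main}]
Fix $t\in\R$ and $\lambda>\lambda_t$, and put $\delta=\lambda_t/2$. Let $Y_n$ be the sum, over all itineraries of length $n$, of the supremum of $e^{-t\ind(f_K^{n/s},z_0)}$ on the points with that itinerary. We first show that $Y_n\leq C_Ke^{n\lambda}$ when $K$ is large.

Fix the visits $i_1<\cdots<i_r$, and sum over the remaining data using Lemma \ref{Lemma:code}(2). A short gap of length $k$ gives the factor $a_k$. A regular visit $i$ gives the factor $\sum_{j=1}^{b_i}e^{-j(d-1)t}=w_i$. At a marked visit we insert $w_i$ at the cost of a constant. To a long gap of length $k$ we charge the cells and the constants at its two ends, together with its share of the error in the index. If a visit lies between two long gaps, we charge its cell to the later one. The total charge is at most
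$$
\exp\big(C\sqrt K+C(k/K)\log K\big),
$$
where $C$ may depend on $t$. Since $k>K$, this is at most $e^{\delta k}$ for large $K$. In the same way, the initial and the final interval cost at most $C_Ke^{\delta k}$ each, where $k$ is the length.

Put $a_k'=a_k$ for $k\leq K$, and $a_k'=e^{\delta k}$ for $k>K$. We have shown that
$$
Y_n\leq C_K\Big(e^{\delta n}+\sum_{r\geq1}\ \sum_{0<i_1<\cdots<i_r\leq n}e^{\delta i_1}w_{i_1}a'_{i_2-i_1}w_{i_2}\cdots w_{i_r}e^{\delta(n-i_r)}\Big).
$$
Let $\mathcal A_K(\lambda)$ be the matrix $\mathcal A(\lambda)$ with $a_k'$ in place of $a_k$. It converges to $\mathcal A(\lambda)$ as $K\ra\infty$, because $\delta<\lambda$. So its spectral radius is less than one for large $K$. Then $\sum_nY_ne^{-n\lambda}$ converges, and $Y_n\leq C_Ke^{n\lambda}$.

By Lemma \ref{Lemma:code}(1), this bounds the pressure at the scale $\rho$. We finally show that the smaller scales contribute almost nothing. Put
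$$
r=\lceil(\log K)^2\rceil,\qquad n_0=\lceil K^{1/4}\rceil,\qquad g=f_K^{n_0}.
$$
By our Gevrey choices, the $j$-th derivatives of $\mu$, of $\tau_\eps$, and of the vector fields which define $\nu$ are at most $K^{Cj}(j!)^2$. These vector fields are also bounded in $C^1$. The variational equations, and the chain rule in the form
$$
\|F_1\circ F_2\|_{C^r}\leq(Cr)^r\|F_1\|_{C^r}\max(1,\|F_2\|_{C^r})^r,
$$
give $\|f_K\|_{C^r}\leq\exp((\log K)^C)$. Applying the chain rule to $f_K^i\circ f_K$ repeatedly, we get
$$
\|g\|_{C^r}\leq\exp\big(n_0(\log K)^{C}\big)\leq1/\rho.
$$
Moreover $\|Dg\|\leq K^{Cn_0}$. So Lemma \ref{Lemma:tail} applies to $g$.

Points which are separated for $f_K$ are separated for $g$, at a smaller scale which does not depend on the length of the orbit. Therefore, for any $\rho'>0$, a set which is $(n/s,\rho')$-separated for $f_K$ has at most $C_{K,\rho'}e^{\delta_Kn/s}$ points with a given itinerary, where
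$$
\delta_K=\frac{C\log r}{n_0}+\frac{C\log K}{r}.
$$
It follows that $P_t(f_K)\leq s\lambda+\delta_K$ for large $K$. Now $\delta_K\ra0$, and $\lambda>\lambda_t$ was arbitrary. Hence $\limsup_KP_t(f_K)\leq s\lambda_t$. The maps $f_K$ do not depend on $t$, and Proposition \ref{Prop:lower} completes the proof.
\end{proof}

\section{Fan's counterexample revisited}

We now specialize Theorem \ref{Thm:main} to $\Phi=\T_{\cO}\circ(-\otimes\cO(-1))$.

\begin{Prop}\label{Prop:Fan}
Let $d\geq3$. The infimum of the topological entropy in the symplectic mapping class $\tau\circ\mu$ is $-\log x$, where $x$ is the unique solution in $(0,1)$ of
$$
1-x^{d+2}=2(1-x)^{d+2}.
$$
If $d$ is even, then $(\tau\circ\mu)^{d+2}$ acts trivially on $H^*(M;\C)$.
\end{Prop}

\begin{proof}
The infimum is $\lambda_0$, and $x=e^{-\lambda_0}$ is determined by $\sum_{k\geq1}a_kx^k=1$. The first claim follows from the Hilbert series $1+\sum_{k\geq1}a_kx^k=(1-x^N)/(1-x)^N$.

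Identifying fibres by $z_1\mapsto\zeta z_1$, we obtain a smooth family over the plane with coordinate $c^N$, punctured at $0$ and $N^{-N}$. Its counterclockwise monodromies at the punctures are $\mu^{-1}$ and $\tau$. So $\mu^{-1}\circ\tau$ is conjugate to the monodromy along a large circle. The latter is represented by the automorphism $z_1\mapsto\zeta^{-1}z_1$ of the Fermat hypersurface, which has order $N$. If $d$ is even, $\tau$ acts on cohomology as a product of commuting reflections. Hence $\tau\circ\mu$ and $\tau^{-1}\circ\mu=(\mu^{-1}\circ\tau)^{-1}$ have the same action.
\end{proof}

For the quintic threefold the infimum is approximately $\log7.72$, and for the sextic fourfold it is approximately $\log9.17$.

\begin{Rmk}
For $d=6$, the square of a Dehn twist is smoothly isotopic to the identity; see \cite{KRW}. By the proof above, $\tau\circ\mu$ is then smoothly isotopic to a diffeomorphism of order $8$. So the minimal entropy is zero in the smooth isotopy class, and is Fan's positive number in the symplectic one.
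\end{Rmk}

\begin{Rmk}
We do not know whether the infimum in Theorem \ref{Thm:main} is attained. We also do not treat words which contain both positive and negative powers of $\tau$ and $\mu$. For such words the first map in Theorem \ref{Thm:LES} can be non-zero, and the resulting cancellations would have to be realized by isotopies.
\end{Rmk}

\end{document}
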